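\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fa}{\mathfrak a}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
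\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Zeta functions of linear algebraic groups]{Zeta Functions of Linear Algebraic Groups, Isomorphic Subgroups and Manin's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G50, 11M41, 14G05, 20E07, 20G30}
\keywords{Zeta functions of algebraic groups, subgroup growth, Hecke operators, rational points of bounded height}

\begin{abstract}
The zeta function of a linear algebraic group over a number field counts adelic points. We solve two corresponding counting problems for rational points, with no hypothesis on the structure of the group. First, we show that the partial zeta function of every class of lattices continues beyond its abscissa of convergence, and that the position and order of the pole do not depend on the class. This gives asymptotic formulae, with a power saving, for the numbers of isomorphic and of proisomorphic subgroups of bounded index in any finitely generated torsion-free nilpotent group. Second, we prove Manin's conjecture for every smooth bi-equivariant compactification of a connected linear algebraic group, for all big line bundles, and with Peyre's constant for the anticanonical bundle. Both results come from the behaviour at large primes of Hecke operators attached to the boundary divisors of a compactification.
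\end{abstract}
\maketitle

\section{Introduction}

Fix a number field $k$ with ring of integers $\mathfrak O$, a linear algebraic group $\cG$ over $k$, and a faithful $k$-rational representation $\rho:\cG\to\GL_n$, through which $\cG$ acts on row vectors. For a finite place $v$, let $\cG_v^+$ consist of the elements of $\cG(k_v)$ with integral matrix. The zeta function of $(\cG,\rho)$ is
\[
Z_{\cG,\rho}(s):=\prod_v\int_{\cG_v^+}|\det\rho(g)|_v^s\,dg,
\]
where $dg$ is the right Haar measure that gives volume one to the stabilizer of $\fo_v^n$. Equivalently, it is the sum of $[\Lambda:M]^{-s}$ over the sublattices $M$ of $\Lambda:=\mathfrak O^n$ that are equivalent to $\Lambda$ under $\cG(k_v)$ for every $v$.

For $\cG=\GL_1$ this is the Dedekind zeta function. The local factors were computed for large classes of split groups by Igusa \cite{Ig}, du Sautoy and Lubotzky \cite{dSL} and Berman \cite{Be}. Recent work treats quasi-split reductive groups \cite{dS}, and the counting of lattices for particular classical groups \cite{BhT}. The product need not continue to the whole plane \cite[Chapter 6]{dSW}, and Berman \cite[Section 1]{Be} asks which features of the Dedekind zeta function survive for arbitrary $\cG$ and $\rho$. One of the oldest such features is Dedekind's asymptotic count of the ideals in a single ideal class. Accordingly, for a sublattice $M$ of finite index in $\Lambda$ we put
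\[
Z_M(s):=\sum_{M'\in M\cG(k),\ M'\subseteq\Lambda}[\Lambda:M']^{-s}.
\]
This series has no Euler product in general. Our first main theorem is the following.

\begin{theorem}\label{classes}
Let $\cG$ be any linear algebraic group over $k$ and let $\rho$ be a faithful representation with $Z_{\cG,\rho}\neq1$. There are a rational number $a>0$ and an integer $b\geq1$ such that, if $Z$ is $Z_{\cG,\rho}$ or any of the series $Z_M$, then for some $\delta>0$
\begin{enumerate}
\item $Z(s)$ converges for $\Re s>a$ and continues to $\Re s>a-\delta$, where its only singularity is a pole of order exactly $b$ at $s=a$;
\item the number of lattices of index at most $x$ counted by $Z$ is
\[
x^a\,p(\log x)+O(x^{a-\delta}),
\]
where $p$ is a polynomial of degree $b-1$.
\end{enumerate}
\end{theorem}

The invariants $a$ and $b$ are given by (\ref{ab}) below. That formula shows that $a$ is unchanged by a finite extension of $k$.

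Grunewald, Segal and Smith \cite{GSS} attached four counting problems to a finitely generated torsion-free nilpotent group $\Gamma$. They concern all subgroups of finite index, the normal ones, those isomorphic to $\Gamma$, and the proisomorphic ones, whose profinite completion is isomorphic to that of $\Gamma$. Asymptotic formulae for the first two were proved by du Sautoy and Grunewald \cite{dSG}. For proisomorphic subgroups the abscissa of convergence is rational \cite{HMR}, and Berman, Glazer and Schein \cite[Section 1.5]{BGS} ask whether the zeta function continues beyond it. We know of no general asymptotic result for isomorphic subgroups. Theorem~\ref{classes} settles both remaining problems.

\begin{corollary}\label{nilpotent}
Let $\Gamma$ be a finitely generated torsion-free nilpotent group with a proper proisomorphic subgroup of finite index. There are $a\in\Q_{>0}$ and $b\geq1$, depending only on the Mal'cev completion of $\Gamma$, such that statements (1) and (2) of Theorem~\ref{classes} hold for the proisomorphic subgroups of $\Gamma$. They also hold for the subgroups isomorphic to any fixed subgroup of finite index, and in particular for those isomorphic to $\Gamma$.
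\end{corollary}

Thus a positive proportion of the proisomorphic subgroups are isomorphic to $\Gamma$.

The series $Z_\Lambda$ counts integral matrices in $\cG(k)$, up to units, by their determinant. Our method also counts all rational points by their height. By a \emph{compactification} of a connected linear algebraic group $G$ we mean a smooth projective variety $X$ that contains $G$ as a dense open subset, and to which left and right translations extend as an action of $G\times G$. For a big line bundle $L$ on $X$, let $a(L)$ be the least real number $a$ such that $aL+K_X$ lies in the pseudo-effective cone $\Eff(X)\subset\Pic(X)_\R$. Let $b(L)$ be the codimension of the smallest face containing $a(L)L+K_X$. Our second main theorem confirms the predictions of Batyrev and Manin \cite{BM} and of Peyre \cite{Pe} for these varieties.

\begin{theorem}\label{manin}
Let $X$ be a compactification of a connected linear algebraic group $G\neq1$ over $k$. Let $\mathsf H$ be the height attached to an adelically metrized big line bundle $L$ on $X$. Then, for some $c>0$,
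\[
\#\{\gamma\in G(k)\mid \mathsf H(\gamma)\leq B\}\sim c\,B^{a(L)}(\log B)^{b(L)-1}\qquad(B\to\infty).
\]
If $L=-K_X$, then $a(L)=1$, the number $b=b(L)$ is the rank of $\Pic X$, and $c$ is Peyre's constant
\[
c=\frac{|H^1(k,\Pic\overline X)|\;\tau_X(X(\A)^{\mathrm{Br}})}{(b-1)!}\int_{\Eff(X)^\vee}e^{\pr{K_X}{y}}\,dy .
\]
\end{theorem}

Here $\tau_X$ is the Tamagawa measure of \cite{Pe}, and $dy$ is normalized by the lattice dual to $\Pic X$. Adelic metrics are taken to be locally constant at finite places. Resolving the closure of $G$ in $\mathbb P(\mathrm M_n\oplus k)$ gives the following.

\begin{corollary}
Let $G\neq1$ be a connected algebraic subgroup of $\GL_n$ over $k$. The number of $\gamma\in G(k)$ with $\prod_v\max_{i,j}(1,|\gamma_{ij}|_v)\leq B$ is asymptotic to $cB^a(\log B)^{b-1}$ for some $c>0$, $a\in\Q_{>0}$ and integer $b\geq1$.
\end{corollary}

Theorem~\ref{manin} was known for tori (Batyrev and Tschinkel \cite{BT}), for vector groups (Chambert-Loir and Tschinkel \cite{CLT2}) and, for the anticanonical height, for unipotent groups (Shalika and Tschinkel \cite{ST}). Wonderful compactifications of adjoint groups were treated by Shalika, Takloo-Bighash and Tschinkel \cite{STT} and by Gorodnik, Maucourant and Oh \cite{GMO}. Some compactifications of $\mathbb G_a\rtimes\mathbb G_m$ were treated by Tanimoto and Tschinkel \cite{TT}. Most of these proofs expand a height zeta function spectrally, and need estimates that are uniform over the automorphic spectrum of the particular group.

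We avoid such estimates by the following observation. A typical adelic point of large height meets each relevant boundary divisor transversally at some large prime. Averaging over its component at that prime applies a Hecke operator. It is therefore enough to show that products of these operators tend to zero on each \emph{fixed} vector orthogonal to the abelian part of the spectrum. This is Theorem~\ref{decay}. Since no uniformity is required, it can be proved by induction on the unipotent radical, along the lines of Kirillov's reduction to the Heisenberg group. The semisimple factors are handled by property $(\tau)$.

Several other ingredients are borrowed. The local computations are those of \cite{De,dSG,CLT3}, and they alone would give Theorem~\ref{classes} for the Euler product $Z_{\cG,\rho}$. Expressing partial zeta functions through twisted Euler products goes back to Dirichlet, and to Bushnell and Reiner \cite{BR} for arithmetic orders. The passage from matrix coefficients to counting follows \cite{DRS,EM,GMO}, and the evaluation of the constant follows the toric case \cite{BT}.

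We obtain no error term in Theorem~\ref{manin}, and we make essential use of both left and right translations. The first limitation suggests the following.

\begin{question}
Does Theorem~\ref{manin} admit a refinement with a power saving, as in Theorem~\ref{classes}(2)?
\end{question}

Section~\ref{s:local} contains the geometry and the local integrals. Section~\ref{s:char} deals with characters of the adelic group, and Section~\ref{s:hecke} with Hecke operators. The main theorems are proved in Sections~\ref{s:classes} and~\ref{s:manin}. Section~\ref{s:example} shows that one part of Dedekind's theorem does not generalize.

Our notation is as follows.
\[
\begin{array}{l|l}
\A,\ \A_f,\ k_\infty&\text{the adeles, the finite adeles, and }k\otimes_\Q\R\\
\fo_v,\ \varpi,\ q&\text{the integers of $k_v$, a uniformizer, the size of the residue field}\\
{[G]}&G(k)\backslash G(\A)\text{, with the right Haar measure}\\
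R&\text{the action of $G(\A)$ by right translation, unitary on }L^2([G])\\
\psi&\text{a fixed non-trivial character of }\A/k\\
|h|&\text{the sum of the absolute values of the coordinates of a vector }h
\end{array}
\]
Standard facts on adelic groups may be found in \cite{PR}. In particular we use Borel's theorem that class numbers are finite.

\section{Integrals over compactifications}\label{s:local}

Let $G\neq1$ be connected, with unipotent radical $U$, and put $H:=G/U$. Compactifications exist by functorial resolution of singularities \cite{Kol}. For the same reason, given finitely many equivariant maps from $G$ to projective $G\times G$-varieties, any compactification is dominated by one on which these maps extend to morphisms.

Fix a compactification $X$. Since $G$ is affine, $X\setminus G$ is a divisor. Let $D_\alpha$ $(\alpha\in\cA)$ be its $k$-irreducible components, and let $k_\alpha$ be the algebraic closure of $k$ in $k(D_\alpha)$. Every geometric component is stable under $G\times G$. Let $\omega\neq0$ be a right invariant form of top degree, and write
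\[
\dv\omega=-\sum_\alpha\kappa_\alpha D_\alpha,\qquad \kappa:=(\kappa_\alpha)\in\Z^\cA .
\]
For $\cB\subseteq\cA$, let $\mathcal R_\cB$ be the ring of regular functions on $G$ that have no pole along any $D_\alpha$ with $\alpha\in\cB$.

Let $\Xi$ be the group of $k$-characters of $G$. By Rosenlicht's lemma there is an exact sequence
\begin{equation}\label{pic}
0\to\Xi\xrightarrow{\ \dv\ }\Z^\cA\to\Pic X\to\Pic G\to0,
\end{equation}
in which $\Pic G$ is finite and $\Pic X$ is free. Let $N\subseteq\R^\cA$ be the annihilator of $\Xi$. Then $N$ is dual to $\Pic(X)_\R$, and $\fa:=\R^\cA/N$ is dual to $\Xi_\R$.

Choose a basis of $\Q^\cA$ containing a basis of $\Xi$, and choose an adelic metric on each of the corresponding $\Q$-line bundles. By linearity we obtain maps $h_v:G(k_v)\to\R^\cA$ such that $\pr{l}{h_v}$ is a local logarithmic height for $\sum l_\alpha D_\alpha$. We use the trivial metrics on $\Xi$, so that $\pr{\dv\lambda}{h_v(g)}=-\log|\lambda(g)|_v$ for $\lambda\in\Xi$. We are free to prescribe the metric on one further divisor $l\notin\Xi_\Q$.

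Let $\Sigma$ be a finite set of places, including the infinite ones, outside which all these data have good reduction. We enlarge it whenever new data are introduced. For $v\notin\Sigma$ put $K_v:=G(\fo_v)$. The $\alpha$-coordinate of $h_v(g)$ is then $n_\alpha(g)\log q$, where $n_\alpha(g)$ is the intersection multiplicity of $g\in X(\fo_v)$ with $D_\alpha$.

The map $h:=\sum_vh_v:G(\A)\to\R^\cA$ has the following properties.
\begin{itemize}
\item[(H1)] Its coordinates are bounded below. It induces a surjective homomorphism $G(\A)\to\fa$, and $h(G(k))\subseteq N$.
\item[(H2)] For fixed $x,x'\in G(\A)$, the difference $h(xgx')-h(g)$ is bounded. It vanishes when $x,x'$ lie in a suitable compact open subgroup $K=\prod K_v$ of $G(\A_f)$. It tends to zero, uniformly in $g$, as $x,x'\to1$ in $G(k_\infty)$.
\end{itemize}
For (H2), note that the invariance of the $D_\alpha$ makes $h_v(xgx')-h_v(g)$ extend continuously to $G(k_v)^2\times X(k_v)$. The extension is locally constant for finite $v$, and $X(k_v)$ is compact.

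Write the right invariant Tamagawa measure as $dg=\prod dg_v$, with $\vol K_v=1$ for $v\notin\Sigma$.

\begin{definition}
An \emph{$\alpha$-prime} is a place $w$ of $k_\alpha$ of degree one over a place $v\notin\Sigma$. It determines a geometrically irreducible component $D_w$ of $D_\alpha$ over $k_v$. Let $S_w$ be the set of $g\in G(k_v)$ with $n_\alpha(g)=1$ whose reduction is a smooth point of $X\setminus G$ lying on $D_w$.
\end{definition}

The sets $S_w$ over a given $v$ are disjoint and bi-invariant under $K_v$. On $S_w$ we have $h_v=(\log q)\mathbf e_\alpha$, where $\mathbf e_\alpha$ is the standard basis vector. We say that a statement holds for \emph{most} $g\in S_w$ if the exceptions have relative measure $O(q^{-1})$. For example, by the Lang--Weil estimates, a function in $k[G]$ with a pole along $D_\alpha$ is non-integral at most $g\in S_w$.

\begin{lemma}\label{volumes}
There is $\delta_0>0$ with the following properties.
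\begin{enumerate}
\item The function $e^{\delta_0|h_v|-\pr\kappa{h_v}}$ is integrable on $G(k_v)$ for every $v$.
\item For $v\notin\Sigma$, its integral over the complement of $K_v\cup\bigcup_{\alpha}\bigcup_{w|v}S_w$ is $O(q^{-3/2})$.
\item If $w$ is an $\alpha$-prime, then $\vol S_w=q^{\kappa_\alpha-1}(1+O(q^{-1/2}))$.
\end{enumerate}
In particular, $\kappa_\alpha\geq1$ for all $\alpha$.
\end{lemma}
\begin{proof}
The measure $m_v:=e^{-\pr\kappa{h_v}}|\omega|_v$ has a continuous density on $X(k_v)$. For $v\notin\Sigma$ it gives each residue disc mass $q^{-\dim G}$, and $dg_v$ is $1+O(q^{-1})$ times $|\omega|_v$. An embedded resolution of the boundary shows that $\int e^{\epsilon|h_v|}dm_v$ is finite for some $\epsilon>0$ independent of $v$. By Denef's formula \cite{De,CLT3}, these integrals are bounded in $v$. This gives (1), with $\delta_0=\epsilon/4$.

A smooth rational point of the reduction of the boundary lies on a single geometric component, which is therefore some $D_w$. So a point of the complement in (2) either reduces to the singular locus of the boundary, or has contact of order at least two at a smooth point. These points have $m_v$-measure $O(q^{-2})$, and H\"older's inequality with exponents $4/3$ and $4$ gives (2). Statement (3) is the Lang--Weil estimate for $D_w$. Finally $\vol S_w\geq1$ for large $q$, because $S_w$ is a non-empty union of cosets $K_vg$.
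\end{proof}

\begin{lemma}\label{fibres}
Let $P$ be a connected normal subgroup of $G$, and suppose that $G\to G/P$ extends to a morphism $\pi$ from $X$ to a compactification of $G/P$. Call $D_\alpha$ horizontal if it meets $\pi^{-1}(G/P)$.
\begin{enumerate}
\item The fibre $X_1:=\pi^{-1}(1)$ is a compactification of $P$. Its boundary components are the scheme-theoretic intersections $D_\alpha\cap X_1$ with $D_\alpha$ horizontal. They have the same $k_\alpha$ and $\kappa_\alpha$ as the $D_\alpha$.
\item If $\cB$ consists of horizontal components, then restriction maps $\mathcal R_\cB$ onto the corresponding ring for $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $X_1\times G\to\pi^{-1}(G/P)$ given by $(x,g)\mapsto xg$ is a $P$-torsor. It is therefore smooth with geometrically connected fibres. The inverse image of $D_\alpha$ is $(D_\alpha\cap X_1)\times G$. Dividing $\omega$ by the pull-back of a right invariant top form on $G/P$ gives a right invariant top form on $P$. This proves (1).

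By descent along $G\to G/P$, the ring $\mathcal R_\cB$ is the module of sections of a quasi-coherent sheaf on $G/P$, whose fibre at $1$ is the ring for $P$. Since $G/P$ is affine, (2) follows.
\end{proof}

\section{Characters of the adelic group}\label{s:char}

Let $T$ be the torus with character group $\Pic\overline X$. Let $\mathcal T\to X$ be a universal torsor under $T$ with a rational point over $1\in G$, and let $\widetilde G$ be its restriction to $G$. By a theorem of Colliot-Th\'el\`ene \cite[Section 5]{CT}, $\widetilde G$ has a group structure, with that point as identity, for which
\[
1\to T\to\widetilde G\to G\to1
\]
is a central extension.

Over $\bar k$ the variety $\mathcal T$ has trivial Picard group and only constant units. Each geometric boundary component of $X$ therefore pulls back to the divisor of a unique function on $\mathcal T$ with value $1$ at the identity. These functions form a basis of the geometric character group of $\widetilde G$. They define a surjection
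\[
\mathbf x:\widetilde G\to Q:=\prod_{\alpha\in\cA}\mathrm{Res}_{k_\alpha/k}\mathbb G_m .
\]
As $\widetilde G$ has trivial geometric Picard group, the kernel $G'$ is an extension by $U$ of the simply connected cover of $[H,H]$.

Let $\cC$ be the quotient of $G(\A)$ by the closed subgroup generated by $G(k)$ and the image of $G'(\A)$. The commutator map of $G$ lifts to $G'$, so $\cC$ is an abelian group. The kernel of $\cC\to\fa$ has finite volume and is thus compact. The subspace of $L^2([G])$ fixed by $G'(\A)$ is $L^2(\cC)$.

We have $H^1(k_v,G')=1$ for finite $v$, and $H^1(k,G')$ satisfies the Hasse principle \cite[Chapter 6]{PR}. Together with Lang's theorem and real approximation for $Q$, this shows that $\mathbf x$ induces an isomorphism
\[
\widetilde G(\A)/\widetilde G(k)G'(\A)\cong Q(\A)/Q(k).
\]
Hence every unitary character $\chi$ of $\cC$ pulls back to a family $(\chi_\alpha)_{\alpha\in\cA}$, where $\chi_\alpha$ is a Hecke character of $k_\alpha$.

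\begin{lemma}\label{characters}
Let $v\notin\Sigma$. The map $\widetilde G(k_v)\to G(k_v)$ is surjective. If $\chi$ is trivial on $K_v$, then every $\chi_\alpha$ is unramified over $v$, and $\chi(g)=\chi_\alpha(w)$ for every $\alpha$-prime $w|v$ and every $g\in S_w$.
\end{lemma}
\begin{proof}
By Lang's theorem and Hensel's lemma, the maps $\mathcal T(\fo_v)\to X(\fo_v)$ and $\widetilde G(\fo_v)\to Q(\fo_v)$ are surjective. If $\tilde g\in\mathcal T(\fo_v)$ lifts $g\in S_w$, then $\mathbf x(\tilde g)$ is a uniformizer at $w$ and a unit in every other component.
\end{proof}

For $\cB\subseteq\cA$ put $N_\cB:=N\cap\R^\cB$. Let $\mathcal X_\cB$ be the group of characters of $\cC$ that are trivial on $K$ and have $\chi_\alpha=1$ for all $\alpha\in\cB$.

\begin{lemma}\label{finite}
Suppose that $\mathcal R_\cB=k$. Then $\R^\cB\to\fa$ is surjective and $\mathcal X_\cB$ is finite. If $\chi$ is trivial on $K$ and each $\chi_\alpha$ with $\alpha\in\cB$ is a power of the norm, then $\chi$ is uniquely the product of an element of $\mathcal X_\cB$ and a character of $\fa$.
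\end{lemma}
\begin{proof}
No non-trivial geometric character of $G$ has its divisor supported away from $\cB$. This gives the first assertion. It also shows that $Q$ is generated by the image of $T$ and the factors indexed by $\cB$. An element of $\mathcal X_\cB$ is therefore trivial on the identity component of $G(k_\infty)$, as well as on $G(k)$ and $K$. There are finitely many such characters, since class numbers are finite.

Suppose that $\chi_\alpha=|\cdot|^{it_\alpha}$ for $\alpha\in\cB$. A sufficiently divisible integral vector $y\in N_\cB$ defines a $k$-cocharacter of $T$. Its image in $Q$ lies in the factors indexed by $\cB$, and the pull-back of $(\chi_\alpha)$ along it is $|\cdot|^{\pm i\pr ty}$. This is trivial, because $T$ maps trivially to $G$. So $t$ annihilates $N_\cB$. It is therefore the restriction to $\cB$ of a unique element of $\Xi_\R$, which provides the required character of $\fa$.
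\end{proof}

\section{Hecke operators attached to boundary divisors}\label{s:hecke}

For an $\alpha$-prime $w|v$ define
\[
T_w:=\frac1{\vol S_w}\int_{S_w}R(g)\,dg .
\]
These operators are contractions, and those over different places $v$ commute. If $E_v$ is the projection onto the $K_v$-fixed vectors, then $T_w=E_vT_wE_v$.

\begin{theorem}\label{decay}
Suppose that $\mathcal R_\cB=k$, and let $f\in L^2([G])$ be orthogonal to $L^2(\cC)$. Then
\[
\Big\|\prod_{\alpha\in\cB}T_{w_\alpha}f\Big\|\to0
\]
when the $w_\alpha$ are $\alpha$-primes over distinct places of $k$ and all their norms tend to infinity.
\end{theorem}

We shall use the following observation repeatedly. Let $G_1$ be a quotient of $G$ by a normal unipotent $k$-subgroup. Then $L^2([G_1])$ is a subspace of $L^2([G])$, and $K_v$ maps onto $G_1(\fo_v)$ for almost all $v$. For a nilpotent element $Y$ of the Lie algebra of $G_1$ over $k_v$, let $E_Y$ be the average of $R$ over the compact group $\exp(\fo_vY)$. If $Y_1$ is nilpotent and integral, and $v$ is outside a finite set, then $E_v=E_vE_{Y_1}$. Hence
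\begin{equation}\label{mautner}
\|E_vR(g)f\|\leq\|E_Yf\|,\qquad\text{where }Y=\Ad(g^{-1})Y_1 .
\end{equation}

Let $H_1,\dots,H_m$ be the $k$-simple factors of the simply connected cover of $[H,H]$, with Lie algebras $\mathfrak h_i$. We need the following uniform version of property $(\tau)$. It rests on Clozel's theorem \cite{Cl}; see \cite[Section 3]{GMO} and \cite{CHH}.

\begin{theorem}\label{tau}
There is $\eta\in(0,1]$ such that, for almost all $v$,
\[
|\langle R(x)f,f\rangle|\leq q^{-\eta}\|f\|^2
\]
whenever $x\in H_i(k_v)\setminus H_i(\fo_v)$, and $f\in L^2([H_i])$ has mean zero and is fixed by $H_i(\fo_v)$.
\end{theorem}

\begin{lemma}\label{semisimple}
Suppose that the matrix of $\Ad(g^{-1})$ on $\mathfrak h_i$ has a pole along $D_\alpha$. For $\alpha$-primes $w$, the operator $T_w$ has norm $O(q^{-\eta/2})$ on the orthogonal complement of the $H_i(\A)$-fixed vectors in $L^2([H])$. The same holds in $L^2([H]/Z_\infty)$, where $Z_\infty$ is the centre of $H(k_\infty)$.
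\end{lemma}
\begin{proof}
Let $f$ be a $K_v$-fixed vector in this complement. Disintegrate the measure along the orbits of $H_i(\A)$. On the orbit of $z\in H(\A)$, the function $f$ gives a function $f_z(y):=f(yz)$ on $[H_i]$, which has mean zero for almost every orbit. The operator $R(x)$ acts on $f_z$ as $R(zxz^{-1})$. Since class numbers are finite, we may choose all the representatives $z$ to be integral outside one finite set of places. So the inequality of Theorem~\ref{tau} holds for $f$, for almost all $v$.

For almost all $v$ the group $H_i$ is quasi-split over $\fo_v$, and $\mathfrak h_i(\fo_v)$ is generated by nilpotent elements. For most $g\in S_w$ we can therefore take $Y\in\mathfrak h_i(k_v)$ non-integral in (\ref{mautner}). Then $\exp(tY)\notin H_i(\fo_v)$ for every unit $t$, and
\[
\|E_vR(g)f\|^2\leq\int_{\fo_v}\langle R(\exp tY)f,f\rangle\,dt\leq(q^{-1}+q^{-\eta})\|f\|^2 .
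\]
It remains to average over $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{decay}]
Let $\cH_\alpha$ be the closed subspace of vectors $f$ such that $\|T_wf\|\to0$ as $w$ runs through the $\alpha$-primes. Let $\cH$ be the closed span of $L^2(\cC)$ and the spaces $\cH_\alpha$ with $\alpha\in\cB$. The $T_{w_\alpha}$ are commuting contractions, and they commute with the projection onto $L^2(\cC)$. It is therefore enough to prove that $\cH=L^2([G])$.

We show that $L^2([G_1])\subseteq\cH$ for every quotient $G_1$ as above, by induction on the dimension of its unipotent radical $U_1$. By hypothesis, each non-constant regular function on $G_1$ has a pole along some $D_\alpha$ with $\alpha\in\cB$. If $U_1=1$, the claim thus follows from Lemma~\ref{semisimple}. Otherwise we may assume that $\cH$ contains all vectors fixed by $V_0(\A)$, whenever $V_0\subseteq U_1$ is a non-trivial normal $k$-subgroup of $G_1$.

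\smallskip
\emph{Case 1: some abelian normal $k$-subgroup $V\subseteq U_1$ of $G_1$ is not central.} Identify $V$ with its Lie algebra. Choose $\alpha\in\cB$ such that $\Ad(g^{-1})|_V$ has a pole along $D_\alpha$. For $\xi\in V^*(k)$ put
\[
f_\xi(x):=\int_{[V]}f(ux)\overline{\psi(\xi(u))}\,du .
\]
Fourier expansion decomposes $L^2([G_1])$ into invariant subspaces indexed by the $G_1(k)$-orbits on $V^*(k)$. On the subspace belonging to the orbit of $\xi$ we have $\|f\|^2=\int|f_\xi|^2$. The integral is over $V(\A)G_\xi(k)\backslash G_1(\A)$, where $G_\xi$ is the stabilizer of $\xi$. If the orbit does not span $V^*$, then its annihilator $V_0$ acts trivially on this subspace, and the inductive hypothesis applies. Suppose that it spans $V^*$.

By density we may assume that $f$ is fixed by $K_v$ for almost all $v$, and that $f_\xi$ vanishes outside $V(\A)G_\xi(k)C$ for a compact set $C$. For almost all $v$, the $v$-components of the elements of $C$ lie in $G_1(\fo_v)$. For $Y\in V(k_v)$, the operator $R(\exp Y)$ multiplies $f_\xi(x)$ by $\psi_v(\xi(\Ad(x_v)Y))$. It follows that
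\[
\|E_Yf\|^2=\|f\|^2\cdot\vol\{x\in G_1(\fo_v)\mid\xi(\Ad(x)Y)\in\fo_v\}.
\]
Suppose that $Y$ is not integral, and let $Y_0$ be a primitive integral multiple of it. The condition on $x$ forces $\xi(\Ad(x)Y_0)\equiv0\bmod\varpi$. For almost all $v$ the orbit of $\xi$ still spans modulo $\varpi$. This congruence is then a non-trivial equation of bounded degree on the geometrically irreducible reduction of $G_1$, so the volume is $O(q^{-1})$. By (\ref{mautner}), $\|E_vR(g)f\|=O(q^{-1/2})$ for most $g\in S_w$. Thus $f\in\cH_\alpha$.

\smallskip
If Case 1 does not apply, the centre $Z$ of $U_1$ is central in $G_1$. We decompose $L^2([G_1])$ according to the characters of the compact group $[Z]$. These are given by linear forms on $Z$. By induction we need only consider the situation in which $Z=\mathbb G_a$ and $Z(\A)$ acts on $f$ through $\psi$. We may again assume that $f$ is fixed by $K_v$ for almost all $v$.

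\smallskip
\emph{Case 2: $U_1\neq Z$.} Let $V$ be the second term of the upper central series of $U_1$, with Lie algebra $\mathfrak v$. The centre of $V$ is abelian and normal in $G_1$, so it equals $Z$. Thus $V$ is a Heisenberg group. Choose $\alpha\in\cB$ such that $\Ad(g^{-1})|_{\mathfrak v}$ has a pole along $D_\alpha$. For most $g\in S_w$ we may scale $Y_1$ in (\ref{mautner}) so that $Y=\varpi^{-1}Y_0$ with $Y_0\in\mathfrak v(\fo_v)$ primitive.

If $Y_0$ is central modulo $\varpi$, then $\exp(\fo_vY)$ acts on $f$ by a non-trivial character, and $E_Yf=0$. Otherwise there is $Y_2\in\mathfrak v(\fo_v)$ with $[Y_2,Y_0]=1$. The $q$ vectors $R(\exp tY)f$, for $t\in\fo_v/\varpi\fo_v$, are then eigenvectors of $\exp(\fo_vY_2)$ with distinct characters. They are orthogonal, so $\|E_Yf\|=q^{-1/2}\|f\|$. Again $f\in\cH_\alpha$.

\smallskip
\emph{Case 3: $U_1=Z$.} Here $G_1=\mathbb G_a\times H$, and $f=(\psi\circ\ell)f'$, where $\ell:G\to\mathbb G_a$ is the projection and $f'\in L^2([H])$. If $f'$ is orthogonal to the vectors fixed by some $H_i(\A)$, then the bound for $\|E_vR(g)f'\|$ in the proof of Lemma~\ref{semisimple} shows that $f\in\cH$. So we may assume that $f'\in L^2(\cC)$. By Lemma~\ref{characters}, $R(g)f'$ is independent of $g\in S_w$. Hence $\|T_wf\|/\|f\|$ is the absolute value of the mean of $\psi_v\circ\ell$ over $S_w$.

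Choose $\alpha\in\cB$ such that $\ell$ has a pole along $D_\alpha$, say of order $j$. Most of $S_w$ lies in residue discs with coordinates $x_1,x_2,\ldots\in\varpi\fo_v$ in which $D_w$ is $x_1=0$ and $\ell$ is $x_1^{-j}$ times a unit. If $v\nmid j$, a change of the coordinate $x_1$ makes this unit a constant $u$. The mean over the part of $S_w$ in such a disc is the mean of $\psi_v(u\varpi^{-j}t^{-j})$ over $t\in\fo_v^\times$. For almost all $v$ this is $-1/(q-1)$ if $j=1$, and $0$ if $j>1$. So $f\in\cH_\alpha$, and the induction is complete.
\end{proof}

\section{Proof of the first main theorem}\label{s:classes}

For the sake of Corollary~\ref{nilpotent} we use the word \emph{lattice} more broadly. It will mean a family $(M_v)$ of compact open neighbourhoods of $0$ in $k_v^n$, with $M_v=\fo_v^n$ for almost all $v$. The index is the ratio of volumes, and $\Lambda$ may be any lattice in this sense.

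\subsection{The invariants}
Let $G$ be the identity component of $\cG$. We may assume that $G\neq1$, since $Z_{\cG,\rho}=1$ for finite $\cG$. For $I\subseteq\{1,\dots,m\}$, let $P_I\subseteq G$ be the inverse image of the subgroup of $H$ generated by the connected centre and the $H_i$ with $i\in I$. Choose $X$ so that Lemma~\ref{fibres} applies to every $P_I$, and so that $\rho$ extends to a morphism $X\to\mathbb P(\mathrm M_n\oplus k)$.

Let $\cA^+$ be the set of $\alpha$ such that $\rho$ has no pole along $D_\alpha$. The remaining components form the support of the pull-back of the hyperplane at infinity. For $\alpha\in\cA^+$, the order $d_\alpha$ of $\det\rho$ along $D_\alpha$ is positive, since $G$ is closed in $\GL_n$.

If $\cA^+$ is empty, then $G$ is closed in $\mathrm M_n$. The monoid of integral matrices in $G(k_v)$ is then compact, so their determinants are units. Taking powers, we see that no element of $\cG(k_v)$ maps $\Lambda_v$ properly into itself, and $Z_{\cG,\rho}=1$. We therefore assume that $\cA^+\neq\emptyset$, and put
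\begin{equation}\label{ab}
a:=\max_{\alpha\in\cA^+}\frac{\kappa_\alpha}{d_\alpha},\qquad
\cB:=\{\alpha\in\cA^+\mid\kappa_\alpha=ad_\alpha\},\qquad b:=|\cB| .
\end{equation}
These do not depend on $\Lambda$.

Each $Z_M$ is a finite sum of series of the same kind for $G$. By the finiteness of class numbers, so is $Z_{\cG,\rho}$. We may thus assume that $\cG=G$ and $Z=Z_M$.

In this section $K$ denotes the stabilizer of $M$ in $G(\A_f)$, and we assume that $M_v=\Lambda_v=\fo_v^n$ for $v\notin\Sigma$. Put $G_v^+:=\{g\in G(k_v)\mid M_vg\subseteq\Lambda_v\}$, and let $\varphi$ be the characteristic function of $G(k)G(k_\infty)K$. Then
\begin{equation}\label{unfold}
Z_M(s)=\frac{[\Lambda:M]^{-s}}{\vol K}\int_{G(\A_f)\cap\prod G_v^+}\varphi(g^{-1})\,|\det g|^s\,dg .
\end{equation}

Let $\cF$ be the finite-dimensional space of functions on $[G]/G(k_\infty)K$. By strong approximation they are invariant under $U(\A)$. So $\cF$ is the space of $G(k_\infty)K$-fixed vectors in $L^2([H]/Z_\infty)$. It contains $\varphi$ and the constants. For $v\notin\Sigma$ we have an operator
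\[
Z_v(s):=\int_{G_v^+}|\det g|_v^sR(g^{-1})\,dg
\]
on $\cF$, and these operators commute for different $v$.

\subsection{Continuation}
\begin{lemma}\label{projections}
For each $\alpha$ there are mutually orthogonal self-adjoint projections $\Pi_{\alpha,\theta}$ on $\cF$, indexed by finitely many Hecke characters $\theta$ of $k_\alpha$ of finite order, such that
\[
T_w^*=\sum_\theta\theta(w)\Pi_{\alpha,\theta}+O(q^{-\eta/2})
\]
for $\alpha$-primes $w$. The projection $\Pi_{\alpha,1}$ fixes the constants. All the $\Pi_{\alpha,\theta}$ commute with one another and with every $Z_v(s)$.
\end{lemma}
\begin{proof}
Let $I$ be the set of $i$ such that $\Ad(g^{-1})|_{\mathfrak h_i}$ has a pole along $D_\alpha$, and put $P:=P_I$. Let $\cF_0\subseteq\cF$ be the subspace fixed by $H_i(\A)$ for all $i\in I$. On its orthogonal complement $T_w=O(q^{-\eta/2})$, by Lemma~\ref{semisimple}.

Let $P'$ be the group attached to $P$ as in Section~\ref{s:char}. The commutator map $G\times P\to P$ lifts to $P'$. So $P(\A)$ is central in $G(\A)$ modulo the image of $P'(\A)$. It follows that $P(\A)$ acts on $\cF_0$ through a finite quotient of the group $\cC$ attached to $P$. Let $f\in\cF_0$ be an eigenvector, with character $\chi$.

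The ring $k[G/P]$ is integral over the ring generated by the entries of $\Ad(g^{-1})|_{\mathfrak h_i}$ for $i\notin I$. Its elements therefore have no pole along $D_\alpha$, so $D_\alpha$ is horizontal. For most $g\in S_w$ we have $\pi(g)\in(G/P)(\fo_v)$, and this group is the image of $K_v$ by Lang's theorem. Such a $g$ lies in $g_1K_v$, where $g_1\in P(k_v)$ belongs to the set $S_w$ formed from the fibre $X_1$. Lemma~\ref{characters}, applied to $P$, gives $T_wf=\chi_\alpha(w)f+O(q^{-1})$. We take $\Pi_{\alpha,\theta}$ to be the projection onto the span of the eigenvectors with $\overline{\chi_\alpha}=\theta$.

By the prime number theorem for Hecke characters, $\Pi_{\alpha,\theta}$ is the limit as $x\to\infty$ of the mean of $\overline{\theta(w)}T_w^*$ over the $\alpha$-primes with norm in $[x,2x]$. Operators at different places commute, so the last assertion follows.
\end{proof}

For $v\notin\Sigma$, the set $G_v^+$ is defined by the vanishing of $n_\alpha$ for all $\alpha\notin\cA^+$. On this set $|\det g|_v=q^{-\sum d_\alpha n_\alpha(g)}$. If $\delta>0$ is small enough, Lemma~\ref{volumes} therefore gives
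\[
Z_v(s)=1+\sum_{\alpha\in\cB}\sum_{w|v}q^{\kappa_\alpha-1-d_\alpha s}\,T_w^*+O(q^{-1-\delta}),
\]
uniformly for $\Re s\geq a-\delta$. On a joint eigenspace of the projections, we may replace $T_w^*$ here by a scalar $\theta_\alpha(w)$, where $\theta_\alpha$ is either a Hecke character of finite order or zero. On this eigenspace
\begin{equation}\label{factor}
\prod_{v\notin\Sigma}Z_v(s)=A_\Sigma(s)\prod_{\alpha\in\cB}L^\Sigma\big(1+d_\alpha(s-a),\theta_\alpha\big).
\end{equation}
Here $L^\Sigma(s,0):=1$, and the operator $A_\Sigma(s)=\prod_{v\notin\Sigma}(1+O(q^{-1-\delta}))$ is bounded and holomorphic for $\Re s>a-\delta$.

For a finite place $v\in\Sigma$, the set $G_v^+$ is bounded in $\mathrm M_n(k_v)$. So the coordinates of $h_v$ outside $\cA^+$ are bounded on it. By Lemma~\ref{volumes}(1), the function $|\det g|_v^{a-\delta}$ is integrable on $G_v^+$ for small $\delta$.

It now follows from (\ref{unfold}) and (\ref{factor}) that $Z_M(s)$ converges for $\Re s>a$ and continues to $\Re s>a-\delta$. It has polynomial growth in vertical strips. Its only possible pole is at $s=a$, and has order at most $b$.

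\subsection{The order of the pole}
Sublattices of $M$ are sublattices of $\Lambda$, so for a lower bound we may take $\Lambda=M$. For real $s>a$, restricting $g_v$ to $K_v$ at the finite places of $\Sigma$ gives
\[
Z_M(s)\geq\Big(\prod_{v\notin\Sigma}Z_v(s)\varphi\Big)(1).
\]
Put $\Pi:=\prod_{\alpha\in\cB}\Pi_{\alpha,1}$. By (\ref{factor}), the coefficient of $(s-a)^{-b}$ on the right is a positive multiple of $(A_\Sigma(a)\Pi\varphi)(1)$. As $\Sigma$ grows, this tends to
\[
(\Pi\varphi)(1)=\|\Pi\varphi\|^2/\|\varphi\|^2 .
\]
This is positive, because $\Pi$ is an orthogonal projection fixing the constants and $\varphi$ has positive mean. So the pole has order exactly $b$, which proves Theorem~\ref{classes}(1). Part (2) follows from the Tauberian theorem for Dirichlet series with non-negative coefficients and polynomial growth in vertical strips \cite[Appendix A]{CLT1}.

\begin{proof}[Proof of Corollary~\ref{nilpotent}]
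Let $\mathfrak n$ be the rational Lie algebra of $\Gamma$, and let $\cG$ be its automorphism group. Let $\Lambda_p\subset\mathfrak n\otimes\Q_p$ be the logarithm of the pro-$p$ completion of $\Gamma$. A subgroup of finite index corresponds to a family of open subgroups of these completions, almost all of them the whole group. It thus gives a sublattice of $\Lambda$, in our sense, of the same index.

By the Mal'cev correspondence, two such subgroups are isomorphic exactly when their lattices lie in the same $\cG(\Q)$-orbit. Their profinite completions are isomorphic exactly when their lattices lie in the same $\cG(\A_f)$-orbit; compare \cite{GSS}. Every sublattice of $\Lambda$ in such an orbit comes from a subgroup. So the proof of Theorem~\ref{classes} applies.
\end{proof}

\section{Proof of the second main theorem}\label{s:manin}

\subsection{The distribution of heights}
We return to the subgroup $K$ of (H2). Let $\cB\subseteq\cA$ be non-empty, and suppose that
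\begin{equation}\label{positive}
\text{$N_\cB$ contains a vector $y$ with $y_\alpha>0$ for all $\alpha\in\cB$.}
\end{equation}
We write $y\to\infty$ to mean that $y\in N_\cB$ and $\min_{\alpha\in\cB}y_\alpha\to\infty$. A measure $\nu$ on $\R^\cA$ is \emph{translation bounded} if its total variation on unit balls is bounded. It has \emph{limit} $\nu^\infty$ if
\[
\int\phi(h-y)\,d\nu(h)\to\int\phi\,d\nu^\infty\qquad(y\to\infty)
\]
for all $\phi\in C_c(\R^\cA)$. We wish to find the limit of
\[
\mu:=\sum_{\gamma\in G(k)}e^{-\pr\kappa{h(\gamma)}}\,\delta_{h(\gamma)},
\]
which is supported on $N$. For a character $\chi$ of $\cC$ trivial on $K$, let $\nu_\chi$ be the image under $h$ of the measure $\chi(g)e^{-\pr\kappa{h(g)}}dg$ on $G(\A)$.

\begin{lemma}\label{convolution}
The measure $\nu_1$ is translation bounded, and the following hold.
\begin{enumerate}
\item If some $\chi_\alpha$ with $\alpha\in\cB$ is not a power of the norm, then $\nu_\chi$ has limit $0$.
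\item If $\chi\in\mathcal X_\cB$, then $\nu_\chi$ has a limit, which is invariant under translation by $\R^\cB$. Moreover $\nu_1^\infty\neq0$.
\item Fix $\alpha\in\cB$ and $x>0$. Consider the adeles that have no component in a set $S_w$ with $w$ an $\alpha$-prime of norm greater than $x$. Their contribution to $\nu_1$ has limit $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The measure $\nu_\chi$ is the convolution of its local analogues, which are finite. By Lemmas~\ref{volumes} and~\ref{characters}, the local measure at $v\notin\Sigma$ is
\[
\delta_0+\sum_\alpha\sum_{w|v}\chi_\alpha(w)q^{-1}\delta_{(\log q)\mathbf e_\alpha}+O(q^{-3/2})
\]
in total variation. Comparing Euler factors, we obtain
\begin{equation}\label{conv}
\nu_\chi=\sigma_\chi*\bigotimes_{\alpha\in\cA}\mathsf L_{\chi_\alpha},\qquad
\mathsf L_\theta:=\sum_{\mathfrak b}\frac{\theta(\mathfrak b)}{\mathrm N\mathfrak b}\,\delta_{\log \mathrm N\mathfrak b}.
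\end{equation}
Here $\mathfrak b$ runs over the ideals of $k_\alpha$ prime to $\Sigma$, and $\sigma_\chi$ is a convolution product that converges in total variation. The mass of $\sigma_1$ is an absolutely convergent product of positive numbers.

Each $\mathsf L_\theta$ is translation bounded. By Hecke's theorem, its translates from $+\infty$ converge to zero if $\theta$ is not a power of the norm. They converge to $\mathrm{Res}_{s=1}\zeta^\Sigma_{k_\alpha}(s)$ times Lebesgue measure if $\theta=1$. Dominated convergence with respect to $\sigma_\chi$ now gives (1) and the first part of (2). Translating $\nu_1^\infty$ in the remaining coordinates gives, in the limit, a positive multiple of Lebesgue measure. So $\nu_1^\infty\neq0$. In (3) we obtain a formula like (\ref{conv}) with the factor indexed by $\alpha$ replaced by $\delta_0$, so the limit is zero.
\end{proof}

\begin{proposition}\label{limit}
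The measure $\mu$ is translation bounded. If $\mathcal R_\cB=k$, then $\mu$ has a non-zero limit $\mu^\infty$, which is invariant under $N_\cB$. If $\cB=\cA$, then
\[
\mu^\infty=|H^1(k,\Pic\overline X)|\;\tau_X(X(\A)^{\mathrm{Br}})\,dy,
\]
where $\tau_X$ is formed with the metric on $-K_X$ given by $\pr\kappa{h_v}$.
\end{proposition}
\begin{proof}
Let $u\geq0$ be a continuous function on $G(\A)$ of integral one. We take it to be the product of the characteristic function of $K$ and a function supported in a small neighbourhood $\Omega$ of $1$ in $G(k_\infty)$. Put
\[
f(x):=\sum_{\gamma\in G(k)}u(\gamma x),\qquad F_y(g):=\phi(h(g)-y)e^{-\pr\kappa{h(g)}} .
\]
Unfolding gives
\begin{align*}
I(y)&:=\int_{G(\A)}F_y(g)\langle R(g)f,f\rangle\,dg\\
&\phantom{:}=\sum_{\gamma\in G(k)}\iint F_y(x^{-1}\gamma x')\,u(x)u(x')\Delta(x)\,dx\,dx',
\end{align*}
where $\Delta$ is a modular character, equal to $1$ on $G(k)$ and on $K$. Since $\nu_1$ is translation bounded, $I(y)$ is bounded on $\R^\cA$. Take $\phi\geq0$ equal to $1$ on a large ball. Then (H2) shows that $\mu$ is translation bounded. Given this, (H2) shows for every $\phi$ that
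\begin{equation}\label{smooth}
\sup_y\Big|I(y)-\int\phi(h-y)\,d\mu(h)\Big|\to0\qquad\text{as $\Omega$ shrinks to $1$.}
\end{equation}

Now suppose that $\mathcal R_\cB=k$, and fix $u$. Write $f=f_0+f_1$ with $f_0\in L^2(\cC)$ and $f_1\perp L^2(\cC)$. Correspondingly $I=I_0+I_1$.

We claim that $I_1(y)\to0$. Partition $G(\A)$ into countably many product sets, by recording for each $v\notin\Sigma$ whether $g_v$ lies in $K_v$, in a particular $S_w$, or in none of these. Fix $x>0$. By Lemma~\ref{convolution}(3), we may discard the pieces which, for some $\alpha\in\cB$, involve no $\alpha$-prime of norm greater than $x$. In each remaining piece choose such a prime $w_\alpha$ for every $\alpha\in\cB$. These lie over distinct places, and on this piece $F_y$ does not depend on the components in the sets $S_{w_\alpha}$. Integrating first over these components gives
\[
\limsup_{y\to\infty}|I_1(y)|\ll\|f_1\|\,\sup\Big\|\prod_{\alpha\in\cB}T_{w_\alpha}f_1\Big\|,
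\]
where the supremum is over all such choices and the implied constant does not depend on $x$. By Theorem~\ref{decay}, the right side tends to zero as $x\to\infty$. This proves the claim.

To treat $I_0$, give $\fa$ the measure $dz$ normalized by the lattice dual to $\Xi$. The measure on $[G]$ maps to $\tau(G)\,dz$, where $\tau(G)$ is the Tamagawa number. Let $u_\chi\,dz$ be the image of $u\overline\chi\,dg$. Expansion along the compact kernel of $\cC\to\fa$ gives
\[
\langle R(g)f_0,f_0\rangle=\frac1{\tau(G)}\sum_\chi\chi(g)\,b_\chi(h(g)),\qquad
b_\chi(h):=\int_\fa u_\chi(z+h)\overline{u_\chi(z)}\,dz .
\]
Here $\chi$ runs over representatives of the characters trivial on $K$, modulo characters of $\fa$. The $b_\chi$ are continuous and $N$-invariant, and $\sum_\chi\sup|b_\chi|=\tau(G)\|f_0\|^2$. By Lemmas~\ref{finite} and~\ref{convolution} and dominated convergence,
\[
\lim_{y\to\infty}I(y)=\frac1{\tau(G)}\sum_{\chi\in\mathcal X_\cB}\int\phi\,b_\chi\,d\nu_\chi^\infty .
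\]
Split $\R^\cA=N\oplus\fa$ by a linear section $\fa\to\R^\cB$. By invariance, $\nu_\chi^\infty=\mu_\chi\otimes dz$ for a measure $\mu_\chi$ on $N$. As $\Omega$ shrinks, each of the finitely many $b_\chi\,dz$ tends to the unit mass at $0\in\fa$. So (\ref{smooth}) shows that $\mu$ has the limit
\[
\mu^\infty=\frac1{\tau(G)}\sum_{\chi\in\mathcal X_\cB}\mu_\chi .
\]

The sum $\sum_{\chi\in\mathcal X_\cB}\nu_\chi$ is $|\mathcal X_\cB|$ times the contribution to $\nu_1$ of the common kernel of $\mathcal X_\cB$. Finitely many right translates of this kernel cover $G(\A)$, and each translation changes $h$ by a bounded amount. Since $\nu_1^\infty\neq0$, we conclude that $\mu^\infty\neq0$.

Finally, let $\cB=\cA$. We use the following results of Sansuc \cite[Sections 8--10]{Sa}. They are unconditional by the Hasse principle for simply connected groups \cite{PR} and Kottwitz's theorem \cite{Ko}. The closure of $G(k)$ in $X(\A)$ is $X(\A)^{\mathrm{Br}}$, the defect of weak approximation $A(G):=\prod_vG(k_v)/\overline{G(k)}$ is a finite abelian group, and
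\[
|A(G)|\,|\mathrm{Sha}(G)|=|H^1(k,\Pic\overline X)|,\qquad\tau(G)=|\Pic G|/|\mathrm{Sha}(G)| .
\]

Shrink $K$ so that it maps trivially to $A(G)$. By Lemma~\ref{characters}, an element of $\mathcal X_\cA$ is trivial on $G(k_v)$ for $v\notin\Sigma$, so it is a character of $A(G)$. Conversely, a character of $A(G)$ is trivial on $G(k_v)$ for almost all $v$. It is also trivial on $G'(\A)$, by weak approximation for $G'$. By Lemma~\ref{characters} again, it lies in $\mathcal X_\cA$. So $\mathcal X_\cA$ is dual to $A(G)$.

The Artin $L$-function of $\Pic\overline X$ is $\prod_\alpha\zeta_{k_\alpha}$ divided by that of the geometric character group of $G$. Comparing the convergence factors in $dg$ and in $\tau_X$, we deduce from (\ref{conv}) that $\nu_\chi^\infty=(\int\chi\,d\tau_X)\,dh$ for $\chi\in\mathcal X_\cA$. By (\ref{pic}), $dh=|\Pic G|\,dy\,dz$. Summing over $\chi$ gives
\[
\mu^\infty=\frac{|\Pic G|\,|A(G)|}{\tau(G)}\,\tau_X(X(\A)^{\mathrm{Br}})\,dy,
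\]
which is the stated formula.
\end{proof}

\subsection{The effective cone}
Let $W\neq0$ be a finite-dimensional subspace of $k[G]$ stable under left and right translations, and let $\sigma$ be the representation on $W$ by right translation. For a basis $(f_i)$ of $W$ we have $f_i(xg)=\sum_jf_j(x)\sigma_{ji}(g)$. It follows that $W$ is the span of the entries of $\sigma$. We use this remark twice.

\begin{lemma}\label{cone}
The cone $\Eff(X)$ is generated by the classes of the $D_\alpha$.
\end{lemma}
\begin{proof}
By (\ref{pic}), a multiple of any effective divisor is equivalent to a divisor $D$ supported on the boundary. Take $W=H^0(X,D)$. Then the character $\det\sigma$ lies in $H^0(X,(\dim W)D)$. So $(\dim W)D$ is equivalent to an effective divisor supported on the boundary.
\end{proof}

Let $L$ be as in Theorem~\ref{manin}. By Lemma~\ref{cone} and the positivity of $\kappa$, the number $a:=a(L)$ is positive and rational. Represent $aL+K_X$ by a vector $\varepsilon\in\Q_{\geq0}^\cA$ with maximal support. Put
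\[
l:=(\kappa+\varepsilon)/a,\qquad\cB:=\{\alpha\mid\varepsilon_\alpha=0\}.
\]
Then $l$ represents $L$ and has positive coordinates. We choose the metrics so that $\log\mathsf H=\pr lh$ on $G(k)$.

The set $\cB$ is non-empty, by the minimality of $a$. By the maximality of the support, an element of $\Xi$ with no pole along the components in $\cB$ has no zero along them either. By Stiemke's lemma this is equivalent to (\ref{positive}). The face of $\Eff(X)^\vee$ annihilated by $aL+K_X$ therefore spans $N_\cB$, and so
\[
b:=b(L)=\dim N_\cB .
\]

\begin{lemma}\label{hopf}
There is a connected normal $k$-subgroup $P\neq1$ with $\mathcal R_\cB=k[G/P]$.
\end{lemma}
\begin{proof}
The ring $\mathcal R_\cB$ is a union of subspaces $W$ as above. For each of them the character $\det\sigma$ lies in $\mathcal R_\cB$, so it is a unit there by what we have just seen. Hence the entries of $\sigma^{-1}$ lie in $\mathcal R_\cB$. Thus $\mathcal R_\cB$ is a Hopf subalgebra of $k[G]$, and it equals $k[G/P]$ for a normal subgroup $P$. It is integrally closed in $k[G]$, so $P$ is connected. It is a proper subring because $\cB\neq\emptyset$.
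\end{proof}

\subsection{Counting}
Put $t:=\log B$ and $\Phi_t(h):=a(t-\pr lh)+\pr\varepsilon h$. Let $\mathcal N(t)$ be the number of points of height at most $B$. Then
\begin{equation}\label{count}
e^{-at}\mathcal N(t)=\int_{\pr lh\leq t}e^{-\Phi_t(h)}\,d\mu(h).
\end{equation}
Let $N_0:=\{y\in N_\cB\mid\pr ly=0\}$, which has dimension $b-1$. A vector $h\in N$ is determined modulo $N_0$ by $\pr lh$ and its coordinates outside $\cB$. By (H1), we have $|h|\ll t$ on the part of the support of $\mu$ that enters (\ref{count}). For $r\geq1$, the subset on which $\Phi_t\leq r$ is therefore covered by $O(r^{|\cA|}t^{b-1})$ unit balls. As $\mu$ is translation bounded,
\begin{equation}\label{tail}
e^{-at}\mathcal N(t)\ll t^{b-1},\qquad
\int_{\pr lh\leq t,\ \Phi_t>r}e^{-\Phi_t}\,d\mu\ll e^{-r/2}t^{b-1}.
\end{equation}

\emph{Suppose first that $\mathcal R_\cB=k$.} Choose $C$ such that all coordinates exceed $1-C$ on the support of $\mu$. Fix $y_0\in N_\cB$ with $\pr l{y_0}=1$, a complement $N_1$ of $N_0$ in $N$, and a lattice $\Gamma_0\subset N_0$ with fundamental parallelepiped $\mathcal P$. The set
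\[
W_r:=\{h\in N_1+\mathcal P\mid\pr lh\leq0,\ \Phi_0(h)\leq r,\ h_\alpha\geq-C\text{ for }\alpha\notin\cB\}
\]
is bounded. Its boundary is $\mu^\infty$-null, by the choice of $C$ and the $N_\cB$-invariance of $\mu^\infty$. The part of (\ref{count}) on which $\Phi_t\leq r$ is the sum of the integrals over $y+W_r$ for $y\in ty_0+\Gamma_0$. For these $y$ we have $\Phi_t(y+h)=\Phi_0(h)$.

Only those $y$ contribute that lie within a bounded distance of $t\mathcal D$, where
\[
\mathcal D:=\{y\in N_\cB\mid y\geq0,\ \pr ly=1\}.
\]
Their number is asymptotic to $\vol(\mathcal D)t^{b-1}$, with the volume normalized by $\Gamma_0$. By (\ref{positive}), all but $o(t^{b-1})$ of them satisfy $\min_{\alpha\in\cB}y_\alpha\geq\sqrt t$. We apply Proposition~\ref{limit}, and then let $r\to\infty$ using (\ref{tail}). This gives
\[
\frac{\mathcal N(t)}{e^{at}t^{b-1}}\to\vol(\mathcal D)\lim_{r\to\infty}\int_{W_r}e^{-\Phi_0}\,d\mu^\infty\in(0,\infty).
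\]

If $L=-K_X$, then $\varepsilon=0$ and $\cB=\cA$. The measure $dy$ restricted to $\Eff(X)^\vee$ has limit $dy$, so the same argument applies to it. Hence $\mathcal N(t)$ is asymptotic to the constant in Proposition~\ref{limit} times
\[
\int_{y\in\Eff(X)^\vee,\ \pr\kappa y\leq t}e^{\pr\kappa y}\,dy\sim\frac{e^tt^{b-1}}{(b-1)!}\int_{\Eff(X)^\vee}e^{-\pr\kappa y}\,dy .
\]
This gives Peyre's constant.

\emph{Now consider the general case}, and let $P$ be as in Lemma~\ref{hopf}. Replace $X$ by a compactification above it to which Lemma~\ref{fibres} applies, and pull back $l$ with its metric. Since $X$ is smooth, all exceptional divisors have positive discrepancy, so they have positive coefficient in $\varepsilon=al-\kappa$. Thus $\cB$, $N_\cB$ and $\mathcal R_\cB$ are unchanged.

The components in $\cB$ are horizontal, and the relation $al=\kappa+\varepsilon$ restricts to the fibre $X_1$. By Lemma~\ref{fibres}(2), the ring $\mathcal R_\cB$ for $P$ is $k$. As $P$ is connected and normal, a power of any $k$-character of $P$ extends to $G$. So the space $N_\cB$ is the same for $P$ as for $G$. For $\gamma\in G(k)$, the function $g\mapsto\mathsf H(g\gamma)$ on $P(k)$ is a height for the restriction of $l$ to $X_1$. By the case already treated, the coset $P(k)\gamma$ contains $(c_\gamma+o(1))e^{at}t^{b-1}$ points of height at most $B$, where $c_\gamma>0$.

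The generators of $k[G/P]$ have poles only on the support of $\varepsilon$. So the rational points with $\pr\varepsilon h\leq r$ have images of bounded height in $G/P$. By Northcott's theorem they lie in finitely many cosets $P(k)\gamma$. By (\ref{tail}), the other points contribute $O(e^{-r/2}e^{at}t^{b-1})$ to $\mathcal N(t)$. Hence the sum $c:=\sum c_\gamma$ over all cosets converges, and $\mathcal N(t)\sim c\,e^{at}t^{b-1}$. This completes the proof of Theorem~\ref{manin}.

\section{A counterexample}\label{s:example}

In Dedekind's theorem the leading constant, too, is the same for all ideal classes. This does not carry over to Theorem~\ref{classes}, even for split tori.

\begin{proposition}
Let $k=\Q(\sqrt{-5})$, $\cG=\mathbb G_m^2$ and $\rho(x,y)=\mathrm{diag}(x,y,y)$. The lattices counted by $Z_{\cG,\rho}$ are not equidistributed among their $\cG(k)$-orbits.
\end{proposition}
\begin{proof}
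These lattices are $M=\mathfrak b\oplus\mathfrak c\oplus\mathfrak c$, where $\mathfrak b$ and $\mathfrak c$ are non-zero ideals. The orbit of $M$ is determined by the two ideal classes. So $Z_M(s)=\zeta_k(s,[\mathfrak b])\,\zeta_k(2s,[\mathfrak c])$, and its residue at $s=1$ is a fixed positive multiple of $\zeta_k(2,[\mathfrak c])$. The class number is two. The two values of $\zeta_k(2,[\mathfrak c])$ differ by $L(2,\theta)$, where $\theta$ is the non-trivial class character. This is an absolutely convergent Euler product, so it is not zero.
\end{proof}

\end{document}
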